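\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\usepackage[capitalise,noabbrev]{cleveref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
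\newcommand{\one}{\mathbf{1}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\CE}{\mathrm{CE}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Str}{\mathrm{Str}}
\newcommand{\Cyc}{\mathrm{Cyc}}
\newcommand{\Perm}{\mathrm{Perm}}
\newcommand{\rBar}{\overline{\mathrm{Bar}}}
\newcommand{\cosk}{\mathrm{cosk}}
\newcommand{\triv}{\mathrm{triv}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\op}{\mathrm{op}}

\title{The Loday--Quillen--Tsygan theorem over the sphere spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the homology of the spectral Lie algebra of infinite matrices over an arbitrary $\bE_1$-ring spectrum $R$. It is the spectrum underlying the free $\bE_\infty$-ring on the suspension of $\TC^+(R)=\mathrm{THH}(R)_{hS^1}$. This extends the theorem of Loday--Quillen and Tsygan from algebras in characteristic zero to all ring spectra, and it gives $\TC^+(R)$ a universal property as the plus construction of $\gl_\infty(R)$. We also prove homological stability for $\gl_n(R)$ when $R$ is connective, and we determine the connective nonunital ring spectra for which the theorem holds. As an application, we compute the stable Lie algebra homology of spherical group rings.
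\end{abstract}

\maketitle

\section{Introduction}

Cyclic homology is the additive analogue of algebraic $K$-theory. The precise form of this statement is the theorem of Loday--Quillen \cite{LQ84} and Tsygan \cite{Tsy83}: for a unital algebra $A$ over a field of characteristic zero, there is an isomorphism
\[
H_*(\gl_\infty(A))\cong \Sym\big(\mathrm{HC}_{*-1}(A)\big).
\]
Cyclic homology has a well-known lift to ring spectra, namely $\TC^+(R)=\mathrm{THH}(R)_{hS^1}$. To our knowledge, its description by Lie algebras has had no such lift. The displayed formula already fails over $\mathbb F_2$ (see \cref{classical-failure}), and Beilinson's version for $p$-adic rings holds only up to isogeny \cite{Bei14}.

Recent work of Angelini-Knoll, Chan, Gerhardt, Merling and P\'eroux \cite{ACGMP} suggests that the sphere spectrum is nevertheless the right base. They identify topological symmetric homology $\mathrm{T}\Sigma(R)$ with the $\bE_\infty$-version of one-dimensional representation homology, with no assumption on the characteristic, and they construct a character map $\TC^+(R)\to\mathrm{T}\Sigma(R)$. In characteristic zero, $n$-dimensional representation homology is Koszul dual to the Lie algebra homology of $n\times n$ matrices \cite{BFPRW17}, and the Loday--Quillen--Tsygan theorem is the counterpart of the description of stable representation homology by characters \cite{BR16}. From this point of view \cite{ACGMP} treats rank one. In this paper we work on the Lie side and let the rank go to infinity.

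An $\bE_1$-ring has an underlying spectral Lie algebra, and we write $\gl_n(R)$ for that of the $n\times n$ matrices over $R$. The Lie algebra homology $\CE(\fg)$ of a spectral Lie algebra is built from the extended powers of $\Sigma\fg$, which replace the exterior powers in the Chevalley--Eilenberg complex. We write $\Sym(X)=\bigoplus_{k\ge0}(X^{\otimes k})_{h\Sigma_k}$. Our main result is the following.

\begin{introtheorem}[\cref{main}]\label{A}
Let $R$ be an $\bE_1$-ring spectrum. There is a natural map of spectral Lie algebras $\tr\colon\gl_\infty(R)\to\TC^+(R)$, where the target has the trivial Lie structure, and it induces an equivalence of cocommutative coalgebras
\[
\CE(\gl_\infty(R))\simeq \Sym\big(\Sigma\,\TC^+(R)\big).
\]
The same holds for unital $\bE_1$-algebras in any presentably symmetric monoidal stable $\infty$-category.
\end{introtheorem}

No connectivity, flatness or completeness is assumed. For modules over a field of characteristic zero this is the classical theorem, and a trace map of homotopy Lie algebras is studied in that setting by Hennion \cite{Hen}. For modules over $\bZ$ it is an integral statement valid for every ring. For the sphere it reads
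\[
\CE(\gl_\infty(\bS))\simeq\Sigma^\infty_+Q(\Sigma\mathbb{CP}^\infty_+).
\]
\cref{A} says that $\TC^+(R)$ is obtained from $\gl_\infty(R)$ by homological localization, in the way that $K$-theory is obtained from $BGL_\infty(R)$ by the plus construction. We state this universal property in \cref{universal}.

For connective rings the equivalence is reached in a range at each finite rank.

\begin{introtheorem}[\cref{main}]\label{B}
Let $R$ be a connective $\bE_1$-ring spectrum. If $n\ge 2m-1$, then the fiber of $\CE(\gl_n(R))\to\Sym(\Sigma\,\TC^+(R))$ is $m$-connective. In particular, $\pi_i\CE(\gl_n(R))$ is independent of $n$ for $n\ge 2i+1$.
\end{introtheorem}

We do not claim that this range is optimal. We also determine how the unit is used. Following Wodzicki \cite{Wod89}, call a nonunital ring spectrum $R$ \emph{H-unital} if $\bS\to\bS\otimes_{R_+}\bS$ is an equivalence, where $R_+$ is the unitalization.

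\begin{introtheorem}[\cref{nonunital}]\label{C}
Let $R$ be a connective nonunital $\bE_1$-ring spectrum. The trace induces an equivalence $\CE(\gl_\infty(R))\simeq\Sym(\Sigma\,\TC^+(R))$ if and only if $R$ is H-unital.
\end{introtheorem}

The classical proof uses the reductivity of $\gl_n(\mathbb Q)$ to pass to invariants, and this step has no analogue over $\bS$. Instead we regard the tensor powers of the matrix algebra as a functor on the downward walled Brauer category and study its coskeleton tower. The bottom layer is indexed by permutations, and its cycles contribute $\TC^+(R)$. Every higher layer contains an open string, which contributes the bar construction of $R$ and therefore vanishes when $R$ is unital. Two further points need an argument over the sphere. The cycles give, a priori, only a twist of $\TC^+(R)$ by a spherical fibration over $BS^1$, and we show that this fibration is trivial. Also, our convergence estimate for the tower requires connectivity, which we remove by passing through free algebras.

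In characteristic zero, the decomposition into strings and cycles is due to Hanlon \cite{Han88}; see also Corti\~nas \cite{Cor05}. The use of Brauer categories to encode stable representation theory is due to Sam--Snowden \cite{SS15}, and the complexes computing traceless tensors are studied in \cite{SSW13}. Dotsenko \cite{Dot23} and Powell \cite{Pow25} develop related methods for Lie algebras of derivations in characteristic zero.

\section{Lie algebra homology and the symmetric category}

In this section we recall spectral Lie algebras and express the Lie algebra homology of an associative algebra as a coend over a subcategory of the symmetric category.

Throughout, $\cC$ is a presentably symmetric monoidal stable $\infty$-category with unit $\one$. A \emph{base change} is a symmetric monoidal colimit-preserving functor between two such categories. An \emph{algebra} is a nonunital $\bE_1$-algebra unless we say that it is unital. For a finite set $U$ we write $S^U$ for the one-point compactification of $\mathbb R^U$, and we write $k$ for $\{1,\dots,k\}$.

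\subsection{Spectral Lie algebras}

Let $\mathbf L$ be the spectral Lie operad \cite{Chi05}, normalized so that its homology is the classical Lie operad in degree zero. This is the operad $s\mathbb L$ of \cite{ABH}. There is a map of operads from $\mathbf L$ to the nonunital $\bE_1$-operad lifting the commutator; see \cite{CS22} and \cite[Theorem 1.2]{ABH}. We use it to regard algebras as Lie algebras. This forgetful functor commutes with products, sifted colimits and base change.

For a Lie algebra $\fg$ in $\cC$, let $\overline\CE(\fg)$ be the suspension of its derived indecomposables, and put $\CE(\fg)=\one\oplus\overline\CE(\fg)$. Thus maps $\overline\CE(\fg)\to\Sigma X$ correspond to Lie maps $\fg\to X^\triv$ into the trivial Lie algebra on $X$. We use the following standard properties; see \cite{FG12,Knu18,BH26}.

\begin{enumerate}
\item[(L1)] The functor $\CE$ commutes with sifted colimits and base change, and $\CE(X^\triv)\simeq\Sym(\Sigma X)$. There is a natural exhaustive increasing filtration on $\CE(\fg)$ with $\gr_k=((\Sigma\fg)^{\otimes k})_{h\Sigma_k}$ for $k\ge0$.
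\item[(L2)] The object $\CE(\fg)$ is naturally a cocommutative coalgebra, compatibly with base change. For $\fg=X^\triv$ the comultiplication is the usual one, induced by the diagonal of $X$. The resulting map $\CE(\fg\times\fh)\to\CE(\fg)\otimes\CE(\fh)$ is an equivalence.
\item[(L3)] If $\fg$ is a connective Lie algebra in spectra, then $H_k(\gr_k)=(H_0(\fg)^{\otimes k}\otimes\mathrm{sgn})_{\Sigma_k}$. Up to sign, the boundary map $H_k(\gr_k)\to H_{k-1}(\gr_{k-1})$ is the Chevalley--Eilenberg differential.
\end{enumerate}

The formula for $\CE(X^\triv)$ and the coalgebra structure express the Koszul duality between $\mathbf L$ and the commutative operad. The filtration comes from placing $\fg$ in filtration one, which makes its associated graded trivial. The last claim of (L2) can be checked on the associated graded. By naturality, (L3) reduces to the multilinear part of a free Lie algebra. There the boundary map is a coderivation of a cofree coalgebra, so it is determined by the case $k=2$, where it is the bracket.

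\subsection{A coend formula}

Let $\cS$ be the category of finite sets and surjections with linearly ordered fibers. It is the subcategory of surjections in the augmented symmetric category $\Delta\Sigma_+$, and it is the symmetric monoidal envelope of the nonunital associative operad. An algebra $R$ in $\cC$ is therefore the same as a symmetric monoidal functor $R^\otimes\colon\cS\to\cC$.

Give $\cP=\Fun(\cS^\op,\Sp)$ the Day convolution product. The Yoneda embedding defines an algebra $u$ in $\cP$. It is universal: for any algebra $R$, the coend $-\otimes_\cS R^\otimes\colon\cP\to\cC$ is a base change carrying $u$ to $R$. Restriction to bijections is a base change from $\cP$ to symmetric sequences, and it carries $u$ to the free algebra on a copy of $\bS$ in arity one.

\begin{definition}
For a functor $N\colon\cS\to\cC$, put $\langle N\rangle=\CE(u)\otimes_\cS N$.
\end{definition}

This construction preserves colimits in $N$, and $\langle R^\otimes\rangle\simeq\CE(R)$. By (L1), it has a natural exhaustive filtration with
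\begin{equation}\label{graded}
\gr_k\langle N\rangle\simeq(S^k\otimes N(k))_{h\Sigma_k},
\end{equation}
where $\Sigma_k$ permutes the coordinates of $S^k$.

\begin{lemma}\label{homology}
Let $N\colon\cS\to\Sp$ be a functor. Suppose that each $N(k)$ is connective with homology concentrated in degree zero, and that $H_0N(k)$ is a free $\bZ[\Sigma_k]$-module. Then $H_*\langle N\rangle$ is naturally the homology of a complex with $(H_0N(k)\otimes\Lambda^k\bZ^k)_{\Sigma_k}$ in degree $k$. Up to sign, its differential is
\[
x\otimes\omega\longmapsto\sum_{i\ne j}\mu_{ij}(x)\otimes\omega_{ij}.
\]
Here $\mu_{ij}$ merges $i$ and $j$, in this order, into one point $ij$, and $\omega_{ij}=ij\wedge\omega'$ when $\omega=i\wedge j\wedge\omega'$.
\end{lemma}

\begin{proof}
By \eqref{graded}, the homology of $\gr_k$ is the stated group, concentrated in degree $k$. It remains to identify the differential. A class $x\in\pi_0N(k)$ is represented by a map $\Sigma^\infty_+\cS(k,-)\to N$, so we may assume that $N$ is corepresentable and $x$ is the identity. Then $\langle N\rangle=\CE(u)(k)$ is the multilinear part of the Lie algebra homology of the free algebra on $k$ generators. The formula now follows from (L3).
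\end{proof}

\subsection{Coefficients in a presheaf}

Let $M$ be a presheaf of finite sets on $\cS$. Then $U\mapsto\bS^{M(U)}$ is a covariant functor. For an algebra $R$ we define
\[
\langle M;R\rangle=\langle\bS^M\otimes R^\otimes\rangle,
\]
where the tensor product is taken objectwise.

Let $p\colon\cS_M\to\cS$ be the category of elements of $M$. Right Kan extension along $p$ is given by the finite product $p_*N(U)=\prod_{m\in M(U)}N(U,m)$. Hence $p_*$ preserves colimits and $\bS^M\otimes R^\otimes\simeq p_*p^*R^\otimes$. Writing $p^*R^\otimes$ as a coend of corepresentable functors gives
\begin{equation}\label{weight}
\langle M;R\rangle\simeq w_M\otimes_{\cS_M}p^*R^\otimes,\qquad\text{where}\quad w_M(c)=\langle p_*\Sigma^\infty_+\cS_M(c,-)\rangle.
\end{equation}

\begin{example}
Let $\Perm(U)$ be the set of permutations of $U$. For $U$ nonempty, let $\Cyc(U)\subset\Perm(U)$ be the set of cyclic orders and let $\Str(U)$ be the set of linear orders. Put $\Cyc(\emptyset)=\Str(\emptyset)=\emptyset$. These are presheaves on $\cS$: one pulls back along a surjection by replacing each point with its ordered fiber. We call the objects of $\cS_\Str$ \emph{strings} and the objects of $\cS_\Cyc$ \emph{cycles}.
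\end{example}

For two presheaves, put $(M*M')(U)=\coprod_{U=U_1\sqcup U_2}M(U_1)\times M'(U_2)$.

\begin{proposition}\label{kunneth}
There is an equivalence $\langle M*M';R\rangle\simeq\langle M;R\rangle\otimes\langle M';R\rangle$.
\end{proposition}

\begin{proof}
Let $u_1$ and $u_2$ be the two tautological algebras in $\Fun((\cS\times\cS)^\op,\Sp)$, so that the Yoneda embedding is $y(U_1,U_2)=u_1^{\otimes U_1}\otimes u_2^{\otimes U_2}$. The functor $\sqcup\colon\cS\times\cS\to\cS$ is the category of elements of the presheaf of subsets. The projections from $u_1\times u_2$ give a map $\sqcup^*(u_1\times u_2)^\otimes\to y$. Its adjoint $(u_1\times u_2)^\otimes\to\sqcup_*y$ is an equivalence by the binomial formula. By (L2),
\[
\langle\sqcup_*y\rangle\simeq\CE(u_1\times u_2)\simeq\CE(u_1)\otimes\CE(u_2).
\]
Given $N,N'\colon\cS\to\cC$, apply the colimit-preserving functor which extends $(N\boxtimes N')(U_1,U_2)=N(U_1)\otimes N'(U_2)$. We obtain $\langle\sqcup_*(N\boxtimes N')\rangle\simeq\langle N\rangle\otimes\langle N'\rangle$. Now take $N=\bS^M\otimes R^\otimes$ and $N'=\bS^{M'}\otimes R^\otimes$. Since $\cS_{M*M'}=\cS_M\times\cS_{M'}$, we have $\sqcup_*(N\boxtimes N')\simeq\bS^{M*M'}\otimes R^\otimes$.
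\end{proof}

\section{Strings and cycles}

In this section we identify $\langle\Str;R\rangle$ with the bar construction and $\langle\Cyc;R\rangle$ with $\Sigma\,\TC^+(R)$.

A \emph{gap} of a string or cycle $c$ is the space between two consecutive elements, and we write $G(c)$ for the set of gaps. A string of length $k$ has $k-1$ gaps and a cycle of length $k$ has $k$. Up to unique isomorphism, a morphism out of $c$ is determined by the set of gaps that it leaves open. For a string this can be any subset of $G(c)$, and for a cycle it can be any nonempty subset.

\begin{lemma}\label{weights}
The spectrum $w_\Str(c)$ is $\Sigma\bS$ if $c$ has length one, and is zero otherwise. The spectrum $w_\Cyc(c)$ is $\Sigma\bS$ for every $c$, and $w_\Cyc$ sends all morphisms to equivalences.
\end{lemma}

\begin{proof}
The spectra in question are finite, so it is enough to compute homology. \Cref{homology} applies, since $\Sigma_k$ acts freely on the surjections onto $k$. The resulting complex has one generator in degree $k$ for each morphism from $c$ to an object of length $k$, taken up to isomorphism. The differential closes one more gap.

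To fix the signs, match each point of the target with the gap that follows it, using a dummy gap for the last point of a string. The differential then becomes the boundary operator of the simplex with vertex set $G(c)$. For a string we obtain the augmented chain complex of this simplex, with the empty face in degree one. It is acyclic unless $G(c)$ is empty. For a cycle we obtain the unaugmented complex, with the vertices in degree one. A morphism of cycles induces the inclusion of a face, which is a quasi-isomorphism.
\end{proof}

\subsection{Strings}

Let $\rBar(R)$ be the cofiber of $\one\to\one\otimes_{R_+}\one$.

\begin{proposition}\label{strings}
There is a natural equivalence $\langle\Str;R\rangle\simeq\rBar(R)$. This object vanishes when $R$ is unital.
\end{proposition}

\begin{proof}
Both sides commute with base change, so we may take $R=u$. As an algebra in symmetric sequences $u$ is free, so $\rBar(u)$ is concentrated in arity one with value $\Sigma\bS$. By \eqref{weight} we have $\langle\Str;u\rangle(U)\simeq\bigoplus_{m\in\Str(U)}w_\Str(U,m)$, which has the same description by \cref{weights}. A presheaf on $\cS$ concentrated in arity one is right Kan extended from that object, so it is determined by its value. This proves the first claim. If $R$ is unital, then $R_+\simeq\one\times R$ and the augmentation is the first projection. Hence $\one\otimes_{R_+}\one\simeq\one$.
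\end{proof}

\subsection{Cycles}

The category $\cS_\Cyc$ is the subcategory of surjections in Connes' cyclic category $\Delta C$. For any algebra $R$ in $\cC$ we define
\[
\TC^+(R)=\operatorname{colim}_{\cS_\Cyc}p^*R^\otimes.
\]
For a unital algebra, the colimit over all of $\Delta C$ is $\mathrm{THH}(R)_{hS^1}$; see \cite[Appendix B]{NS18} and \cite[\S2.2]{ACGMP}. The next lemma shows that the two definitions agree.

\begin{lemma}\label{cofinal}
The inclusion $\cS_\Cyc\to\Delta C$ is cofinal. In particular, $|\cS_\Cyc|\simeq|\Delta C|\simeq BS^1$.
\end{lemma}

\begin{proof}
By \cite[Theorem 4.1.3.1]{HTT}, we must show that $\cS_\Cyc\times_{\Delta C}\Delta C_{c/}$ is weakly contractible for every $c$. The self-duality of $\Delta C$ sends a cycle to its cycle of gaps and exchanges surjections with injections. A morphism into $G(c)$ is determined by its linearly ordered fibers. So the comma category is opposite to the category $\mathcal A$ of $G(c)$-indexed families of finite linearly ordered sets, not all empty, and order-preserving injections.

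Map $\mathcal A$ to the poset of nonempty subsets of $G(c)$ by taking the support of a family. The families whose support contains $E$ form the category $(\Delta^{\mathrm{inj}})^E\times(\Delta^{\mathrm{inj}}_+)^{G(c)\setminus E}$. This is weakly contractible, because $\Delta^{\mathrm{inj}}$ is \cite[Lemma 6.5.3.7]{HTT} and $\Delta^{\mathrm{inj}}_+$ has an initial object. By Quillen's Theorem A, the category $\mathcal A$ is weakly equivalent to a poset with a maximum.
\end{proof}

\begin{proposition}\label{cycles}
The presheaf $w_\Cyc$ is equivalent to the constant presheaf $\Sigma\bS$. Consequently there is an equivalence $\langle\Cyc;R\rangle\simeq\Sigma\,\TC^+(R)$, natural in $R$ and compatible with base change.
\end{proposition}

\begin{proof}
Write $w=w_\Cyc$. By \cref{weights,cofinal}, the presheaf $\Sigma^{-1}w$ is classified by a map $\xi\colon BS^1\to B\mathrm{GL}_1(\bS)$. We show that $\xi$ is null.

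Fix a cycle $c$ of length $k$, with automorphism group $C_k$. The map $BC_k\to|\Delta C|\simeq BS^1$ is induced by the inclusion of the $k$-th roots of unity \cite[Chapter 7]{Lod92}. Let $N$ be the quotient of $\Sigma^\infty_+\cS_\Cyc(c,-)$ by the subfunctor of noninvertible morphisms. It carries an action of $C_k$, and we compute $\langle p_*N\rangle\simeq w\otimes_{\cS_\Cyc}N$ equivariantly in two ways.

First, $p_*N$ is concentrated in arity $k$, where it is the suspension spectrum of the set of bijections $c\to k$. By \eqref{graded}, the spectrum $\langle p_*N\rangle$ is the sphere of the regular representation $\rho$ of $C_k$.

Second, the morphisms out of $c$ form the poset of nonempty subsets of $G(c)$. Its nerve is the simplex $\Delta^{G(c)}$, and the noninvertible morphisms form the boundary. Since $w$ is locally constant, its restriction to this poset is equivariantly constant with value $w(c)$. Therefore
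\[
w\otimes_{\cS_\Cyc}N\simeq w(c)\otimes\big(\Delta^{G(c)}/\partial\Delta^{G(c)}\big)\simeq w(c)\otimes S^{\rho-1}.
\]
Comparing the two answers, $w(c)$ is $\Sigma\bS$ with the trivial action. Thus $\xi$ is null on $BC_k$ for every $k$.

The space $B\mathrm{GL}_1(\bS)$ is an infinite loop space with finite homotopy groups. The map $B(\mathbb Q/\bZ)\to BS^1$ is an isomorphism on cohomology with finite coefficients, so it suffices to show that $\xi$ is null on $B(\mathbb Q/\bZ)$. Every finite subcomplex of this space lies in some $BC_k$, so $\xi$ is null on all finite subcomplexes. The $\lim^1$ term in the Milnor sequence is that of a tower of finite groups, and so it vanishes. Hence $\xi$ is null.

We fix a trivialization of $w$ once and for all. The last claim then follows from \eqref{weight}.
\end{proof}

\section{The trace map}

In this section we construct the trace and reduce our main results to a statement about functors on the walled Brauer category.

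\subsection{The walled Brauer category}

\begin{definition}
The objects of $\cD$ are pairs $(A,B)$ of finite sets of the same cardinality, which we call the \emph{size}. A morphism $(A,B)\to(A',B')$ consists of injections $A'\to A$ and $B'\to B$, together with a bijection, or \emph{matching}, between the complements of their images. Disjoint union makes $\cD$ symmetric monoidal, with unit $0=(\emptyset,\emptyset)$.
\end{definition}

There is a symmetric monoidal functor $\iota\colon\cS\to\cD$ with $\iota U=(U,U)$. For each fiber $s_1<\dots<s_r$ of a surjection, it keeps $s_1\in A$ and $s_r\in B$, and it matches $s_i\in B$ with $s_{i+1}\in A$.

For $1\le n\le\infty$, let $P_n(A,B)$ be the suspension spectrum of the set of colorings of $A\sqcup B$ by $n$ colors, with a disjoint base point. A morphism restricts a coloring if all matched points have equal colors, and sends it to the base point otherwise. This defines a symmetric monoidal functor $P_n\colon\cD\to\Sp$, and $P_\infty=\operatorname{colim}P_n$. The algebra $P_n\iota$ is the matrix algebra $M_n(\bS)$, spanned by the matrix units $e_{ij}$. We write $\gl_n(R)$ for the Lie algebra underlying $M_n(\bS)\otimes R$.

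For any functor $F\colon\cD\to\Sp$, put
\[
C(F;R)=\langle F\iota\otimes R^\otimes\rangle.
\]
This preserves colimits in $F$, and $C(P_n;R)\simeq\CE(\gl_n(R))$. For $d\in\cD$, let $J_d$ be the functor $c\mapsto\bS^{\cD(c,d)}$.

\begin{proposition}\label{injectives}
If $d$ has size $m$, then
\[
C(J_d;R)\simeq\bigoplus_{\Sigma_m}\rBar(R)^{\otimes m}\otimes\langle\Perm;R\rangle.
\]
\end{proposition}

\begin{proof}
A morphism $\iota U\to d=(A,B)$ defines a directed graph on $U$, with one arrow for each matched pair. The graph is a disjoint union of cycles and of $m$ strings. The strings begin at the points of $A$ and end at the points of $B$, so they determine a bijection $A\to B$. Precomposition with a morphism of $\cS$ replaces each vertex by its ordered fiber. Hence $\cD(\iota(-),d)\cong\coprod_{\Sigma_m}\Str^{*m}*\Perm$ as presheaves. Now apply \cref{kunneth,strings}.
\end{proof}

\subsection{Construction of the trace}

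\begin{construction}\label{trace}
Let $R$ be an algebra in $\cC$ and put $X=\TC^+(R)$. Give $\cQ=\Fun(\cD^\op,\cC)$ the Day convolution product. Write $y$ for the Yoneda embedding and $\eta\colon\cC\to\cQ$ for the base change $Z\mapsto y(0)\otimes Z$. The symmetric monoidal functor $U\mapsto y(\iota U)\otimes R^{\otimes U}$ is an algebra in $\cQ$. Let $\fg$ be its Lie algebra.

A functor $F\colon\cD\to\Sp$ gives a colimit-preserving functor $\ell_F=F\otimes_\cD-\colon\cQ\to\cC$, and $\ell_F\CE(\fg)\simeq C(F;R)$. The functor $\ell_{P_n}$ is a base change which carries $\fg$ to $\gl_n(R)$. The functor $\ell_{J_0}$ is left adjoint to $\eta$, since $J_0(c)$ is dual to $\Sigma^\infty_+\cD(c,0)$.

Restriction along $\Cyc\subset\Perm$ gives, by \cref{cycles}, a map
\[
\tau\colon\ell_{J_0}\CE(\fg)=\langle\Perm;R\rangle\longrightarrow\langle\Cyc;R\rangle\simeq\Sigma X.
\]
Its adjoint restricts to a map $\overline\CE(\fg)\to\eta\Sigma X$, which corresponds to a Lie map $t\colon\fg\to(\eta X)^\triv$. The \emph{trace} is the Lie map
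\[
\tr_n=\ell_{P_n}(t)\colon\gl_n(R)\longrightarrow\TC^+(R)^\triv.
\]
\end{construction}

Let $\varphi\colon\langle\Perm;R\rangle\to\Sym(\Sigma X)$ be adjoint to $\CE(t)\colon\CE(\fg)\to\eta\,\Sym(\Sigma X)$. There is a canonical map $P_n\to J_0$ which is the identity of $\bS$ at the object $0$. It identifies $\ell_{P_n}\eta$ and $\ell_{J_0}\eta$ with the identity functor. By naturality, $\CE(\tr_n)$ is therefore the composite
\begin{equation}\label{factorization}
C(P_n;R)\longrightarrow C(J_0;R)=\langle\Perm;R\rangle\xrightarrow{\ \varphi\ }\Sym(\Sigma X).
\end{equation}

\begin{proposition}\label{permutations}
The map $\varphi$ is an equivalence for every algebra $R$.
\end{proposition}

\begin{proof}
The construction of $\varphi$ commutes with base change, so it suffices to treat $R=u$. Let $W$ be the symmetric sequence given by $\bS$ in arity one, with the trivial algebra structure, and let $q$ be the base change out of $\cP$ which carries $u$ to $W$. For $Y\in\cP$, the spectrum $q(Y)(k)$ is the cofiber of the map to $Y(k)$ from the colimit of the $Y(U)$ over the noninvertible morphisms $k\to U$. By induction on $k$, the functor $q$ is conservative. So we may take $R=W$.

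Now $\fg$ is concentrated in arity one, so it is a trivial Lie algebra. In arity $U$ we have
\[
\CE(\fg)(U)\simeq S^U\otimes y(\iota U),\qquad \Sigma X(U)\simeq S^U\otimes\bS^{\Cyc(U)}.
\]
The source of $\varphi$ in arity $U$ is thus $S^U\otimes\bS^{\Perm(U)}$. The target is the sum, over the unordered partitions $\{U_1,\dots,U_r\}$ of $U$ into nonempty blocks, of $\Sigma X(U_1)\otimes\dots\otimes\Sigma X(U_r)$. By the cycle decomposition of permutations, this is also $S^U\otimes\bS^{\Perm(U)}$.

Let $\sigma$ be a permutation with cycles $\gamma_i\in\Cyc(U_i)$. By (L2), the projection of the target onto the factor indexed by $\sigma$ is the $r$-fold comultiplication followed by the projections onto the factors indexed by the $\gamma_i$. The map $\CE(t)$ is a coalgebra map, and its projection to $\eta\Sigma X$ is adjoint to $\tau$. By (L2) again, the $(U_1,\dots,U_r)$-component of the comultiplication of $\CE(\fg)$ is the identification of $y(\iota U)$ with $\bigotimes_iy(\iota U_i)$. It follows that the $\sigma$-component of $\CE(t)$ is induced by $\gamma_1\sqcup\dots\sqcup\gamma_r=\sigma\colon\iota U\to0$. The adjoint of this map is the projection of $\bS^{\Perm(U)}$ onto the factor indexed by $\sigma$. Thus $\varphi$ is the identity matrix in each arity.
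\end{proof}

\section{The Loday--Quillen--Tsygan theorem}

It remains to study the first map in \eqref{factorization}. In this section we interpolate between $P_n$ and $J_0$ by a tower, and we prove the three theorems of the introduction.

\subsection{Traceless tensors}

For $F\colon\cD\to\Sp$, let $\cosk_mF$ be the right Kan extension of the restriction of $F$ to the objects of size at most $m$. We have $\cosk_0P_n=J_0$. For $m\ge1$, fix an object $d$ of size $m$ and put
\[
T_mF=\mathrm{fib}\big(F(d)\to\cosk_{m-1}F(d)\big).
\]
This spectrum has an action of $\mathrm{Aut}(d)=\Sigma_m\times\Sigma_m$.

The fiber $L_mF$ of $\cosk_mF\to\cosk_{m-1}F$ is right Kan extended from size at most $m$, and it vanishes in size less than $m$. It is therefore the right Kan extension of $T_mF$ from $B\mathrm{Aut}(d)$. Since $\mathrm{Aut}(d)$ acts freely on the finite sets $\cD(c,d)$, the norm map gives
\begin{equation}\label{layer}
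L_mF\simeq(J_d\otimes T_mF)^{h\mathrm{Aut}(d)}\simeq(J_d\otimes T_mF)_{h\mathrm{Aut}(d)}.
\end{equation}
In particular, each value of $L_mF$ is a finite sum of copies of $T_mF$, and
\begin{equation}\label{layer-homology}
C(L_mF;R)\simeq\big(C(J_d;R)\otimes T_mF\big)_{h\mathrm{Aut}(d)}.
\end{equation}

\begin{proposition}\label{traceless}
If $2m-1\le n\le\infty$, then $T_mP_n$ is connective.
\end{proposition}

\begin{proof}
Up to unique isomorphism, the morphisms out of $d=(A,B)$ are the partial matchings $\mu$ between $A$ and $B$. So $\cosk_{m-1}P_n(d)$ is a limit over the finite poset of nonempty partial matchings. In particular $T_m$ commutes with filtered colimits, and we may assume that $n$ is finite.

This poset is the face poset of a simplicial complex. Hence the homology of the finite spectrum $T_mP_n$ is computed by a complex with $\bigoplus_{|\mu|=j}H_0P_n(d\setminus\mu)$ in degree $-j$. Its differential is the signed sum of the contractions along one more pair.

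Take $A=B=\{1,\dots,m\}$ and number the colors $2,\dots,n+1$. Identify colorings with the monomials in variables $x_{a,c}$ and $y_{b,c}$ which have degree one in each $a\in A$ and each $b\in B$. The transpose of contraction along $(a,b)$ is multiplication by
\[
\omega_{ab}=\sum_cx_{a,c}\,y_{b,c}.
\]
So the dual of our complex is the multilinear part of the Koszul complex of the $m^2$ elements $\omega_{ab}$.

Give $x_{a,c}$ the weight $-(c-2a)^2$ and $y_{b,c}$ the weight $-(c-2b)^2$. The monomial $x_{a,c}y_{b,c}$ then has weight $-2(c-a-b)^2-2(a-b)^2$. Since $a+b\le2m\le n+1$, the unique term of $\omega_{ab}$ of largest weight is $x_{a,a+b}\,y_{b,a+b}$. These $m^2$ monomials involve pairwise disjoint sets of variables, so they form a regular sequence over any field. Filtering by weight, we see that the multilinear Koszul complex is acyclic in positive degrees over any field. It is a finite complex of finitely generated free abelian groups, so its dual has homology only in degree zero. Thus the finite spectrum $T_mP_n$ has homology only in degree zero.
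\end{proof}

Write $F^{(m)}$ for the fiber of $P_n\to\cosk_mP_n$. There are fiber sequences
\begin{equation}\label{tower}
F^{(m)}\longrightarrow F^{(m-1)}\longrightarrow L_mP_n.
\end{equation}
By \eqref{factorization} and \cref{permutations}, the fiber of $\CE(\tr_n)$ is $C(F^{(0)};R)$.

\begin{corollary}\label{convergence}
Let $R$ be a connective algebra in spectra. If $2m-1\le n\le\infty$, then $C(F^{(m)};R)$ is $m$-connective.
\end{corollary}

\begin{proof}
By \eqref{layer} and \cref{traceless}, the functor $\cosk_mP_n$ takes connective values. So the values of $F^{(m)}$ are $(-1)$-connective, and they vanish in size at most $m$. By \eqref{graded}, the piece $\gr_k$ of $C(F^{(m)};R)$ vanishes for $k\le m$ and is $(k-1)$-connective for $k>m$.
\end{proof}

\subsection{Proofs of the main results}

We begin with connective ring spectra.

\begin{proposition}\label{connective}
Let $R$ be a connective algebra in spectra with $\rBar(R)\simeq0$. If $2m-1\le n\le\infty$, then the fiber of $\CE(\tr_n)$ is $m$-connective. In particular, $\CE(\tr_\infty)$ is an equivalence.
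\end{proposition}

\begin{proof}
By \cref{injectives} and \eqref{layer-homology}, we have $C(L_aP_n;R)\simeq0$ for all $a\ge1$. Hence $C(F^{(0)};R)\simeq C(F^{(m)};R)$ by \eqref{tower}, and \cref{convergence} applies. For $n=\infty$ this holds for every $m$.
\end{proof}

\begin{theorem}\label{main}
Let $R$ be a unital $\bE_1$-algebra in $\cC$.
\begin{enumerate}
\item The trace induces an equivalence of coalgebras $\CE(\gl_\infty(R))\simeq\Sym(\Sigma\,\TC^+(R))$.
\item Suppose that $\cC$ is the category of modules over a connective $\bE_\infty$-ring and that $R$ is connective. If $n\ge2m-1$, then the fiber of $\CE(\tr_n)$ is $m$-connective.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Phi_n(R)$ be the fiber of $\CE(\tr_n)$. As a functor of unital algebras, $\Phi_n$ commutes with sifted colimits and with base change. Write $T(Y)$ for the free unital algebra on an object $Y$. The value of $\Phi_n$ on $T(W)$, where $W$ is the generator of the category of symmetric sequences, is a symmetric sequence $(\Phi_n[r])_{r\ge0}$. By base change, for any $Y\in\cC$ we have
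\[
\Phi_n(T(Y))\simeq\bigoplus_{r\ge0}\big(\Phi_n[r]\otimes Y^{\otimes r}\big)_{h\Sigma_r}.
\]
Take $Y=\bS^{\oplus r}$ in spectra. Then $Y^{\otimes r}$ has $\Sigma^\infty_+\Sigma_r$ as an equivariant summand, so $\Phi_n[r]$ is a retract of $\Phi_n(T(Y))$. The ring $T(Y)$ is connective and unital. By \cref{strings,connective}, the spectrum $\Phi_n[r]$ is $m$-connective for $n\ge2m-1$, and $\Phi_\infty[r]\simeq0$.

It follows that $\Phi_\infty$ vanishes on all free algebras in any $\cC$. Every unital algebra is a geometric realization of free ones, so $\Phi_\infty(R)\simeq0$. Since $\CE(\tr_\infty)$ is a coalgebra map, this proves (1). In the situation of (2), the module $\Phi_n(T(Y))$ is $m$-connective whenever $Y$ is connective, and $R$ is a geometric realization of algebras of this form.
\end{proof}

\begin{theorem}\label{nonunital}
Let $R$ be a connective nonunital $\bE_1$-ring spectrum. Then $\CE(\tr_\infty)$ is an equivalence if and only if $\rBar(R)\simeq0$.
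\end{theorem}

\begin{proof}
One direction is \cref{connective}. Suppose that $\rBar(R)\not\simeq0$, and let $c\ge1$ be the lowest degree in which it has a nonzero homotopy group. Take $n=\infty$. By \cref{injectives,traceless} and \eqref{layer-homology}, the spectrum $C(L_aP_\infty;R)$ is $ac$-connective. Combining this with \eqref{tower} and with \cref{convergence} for $m=2c$, we see that $C(F^{(1)};R)$ is $2c$-connective. Therefore
\[
\pi_cC(F^{(0)};R)\longrightarrow\pi_cC(L_1P_\infty;R)=\pi_c\big(\rBar(R)\otimes\langle\Perm;R\rangle\otimes T_1P_\infty\big)
\]
is surjective. The spectrum $\langle\Perm;R\rangle\simeq\Sym(\Sigma\,\TC^+(R))$ has $\bS$ as a summand. So does $T_1P_\infty$, which is the fiber of the matrix trace $M_\infty(\bS)\to\bS$ and contains the summand spanned by $e_{12}$. Hence the target contains $\pi_c\rBar(R)\ne0$, and the fiber of $\CE(\tr_\infty)$ is nonzero.
\end{proof}

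\subsection{The universal property of $\TC^+$}

Call a Lie algebra $\fh$ \emph{homologically local} if $\mathrm{Map}(-,\fh)$ inverts all the maps inverted by $\CE$. Trivial Lie algebras are homologically local, because $\mathrm{Map}(\fg,Z^\triv)\simeq\mathrm{Map}(\overline\CE(\fg),\Sigma Z)$. The class is closed under limits, so it contains every Lie algebra built from trivial ones by pullbacks and towers.

\begin{corollary}\label{universal}
For a unital $\bE_1$-algebra $R$, the trace $\gl_\infty(R)\to\TC^+(R)^\triv$ is the initial map from $\gl_\infty(R)$ to a homologically local Lie algebra.
\end{corollary}

\begin{proof}
The target is homologically local, and $\CE$ inverts the map by \cref{main}.
\end{proof}

\section{Computations}

In this section we spell out \cref{main} in some examples and compare it with ordinary Lie algebra homology. We write $QZ=\Omega^\infty\Sigma^\infty Z$, and $LY$ for the free loop space of $Y$.

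\begin{corollary}
For a pointed connected space $Y$, there is an equivalence of spectra
\[
\CE\big(\gl_\infty(\Sigma^\infty_+\Omega Y)\big)\simeq\Sigma^\infty_+Q\big(\Sigma(LY_{hS^1})_+\big).
\]
In particular, $\CE(\gl_\infty(\bS))\simeq\Sigma^\infty_+Q(\Sigma\mathbb{CP}^\infty_+)$.
\end{corollary}

\begin{proof}
There is an $S^1$-equivariant equivalence $\mathrm{THH}(\Sigma^\infty_+\Omega Y)\simeq\Sigma^\infty_+LY$ \cite[\S IV.3]{NS18}. For a connected pointed space $Z$, the Snaith splitting gives $\Sym(\Sigma^\infty Z)\simeq\Sigma^\infty_+QZ$. Now apply \cref{main}.
\end{proof}

\begin{corollary}\label{discrete}
Let $k$ be a commutative ring and let $A$ be a unital $k$-algebra. Write $\mathrm{HC}(A/k)$ for the derived cyclic complex. Forming all constructions in the derived category of $k$, we have
\[
\CE(\gl_\infty(A))\simeq\bigoplus_{r\ge0}\big((\Sigma\,\mathrm{HC}(A/k))^{\otimes_kr}\big)_{h\Sigma_r}.
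\]
For $A=k$, the homology of this complex is $H_*(Q(\Sigma\mathbb{CP}^\infty_+);k)$.
\end{corollary}

\begin{proof}
The first claim is \cref{main} for $k$-modules. The second follows from the previous corollary by base change.
\end{proof}

Since $\mathrm{THH}$ is Morita invariant, \cref{main} also shows that $\CE(\gl_\infty(R))$ is a Morita invariant of $R$. This contrasts with topological symmetric homology, which vanishes on $M_n(\bZ)$ for $n\ge2$ \cite[\S5.2]{ACGMP}.

\begin{remark}\label{classical-failure}
The extended powers on the left side of \cref{discrete} cannot be replaced by exterior powers. Consider the ordinary Chevalley--Eilenberg complex of $\gl_\infty(\mathbb F_2)$ in weight $2(\varepsilon_1-\varepsilon_2)$. It vanishes in degree two. In degree three it has the basis $z_c=e_{12}\wedge e_{1c}\wedge e_{c2}$, for $c\ge3$. In degree four it is spanned by the chains
\[
z_c\wedge e_{ii},\qquad e_{1c}\wedge e_{c2}\wedge e_{1d}\wedge e_{d2},\qquad e_{12}\wedge e_{1c}\wedge e_{cd}\wedge e_{d2}\qquad(c,d\ge3,\ c\ne d),
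\]
whose boundaries are $0$, $z_c+z_d$ and $z_c+z_d$. So $z_3$ is a nonzero homology class. The same holds in every weight $2(\varepsilon_i-\varepsilon_j)$ with $i\ne j$, and so the ordinary group $H_3(\gl_\infty(\mathbb F_2))$ is infinite-dimensional. By \cref{discrete}, the homology of the spectral Lie algebra is finite-dimensional in each degree.
\end{remark}

\begin{thebibliography}{BFPRW17}

\bibitem[ABH]{ABH} O. Antol\'in Camarena, L. Brantner and G. Heuts, \emph{Poincar\'e--Birkhoff--Witt theorems in higher algebra}, arXiv:2501.03116.

\bibitem[ACGMP]{ACGMP} G. Angelini-Knoll, D. Chan, T. Gerhardt, M. Merling and M. P\'eroux, \emph{Topological symmetric and braid homologies}, arXiv:2605.22946.

\bibitem[Bei14]{Bei14} A. Beilinson, \emph{Relative continuous $K$-theory and cyclic homology}, M\"unster J. Math. 7 (2014).

\bibitem[BFPRW17]{BFPRW17} Y. Berest, G. Felder, S. Patotski, A. Ramadoss and T. Willwacher, \emph{Representation homology, Lie algebra cohomology and the derived Harish-Chandra homomorphism}, J. Eur. Math. Soc. 19 (2017).

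\bibitem[BH26]{BH26} M. Blans and G. Heuts, \emph{A characterization of the spectral Lie operad}, arXiv:2606.17313.

\bibitem[BR16]{BR16} Y. Berest and A. Ramadoss, \emph{Stable representation homology and Koszul duality}, J. Reine Angew. Math. 715 (2016).

\bibitem[Chi05]{Chi05} M. Ching, \emph{Bar constructions for topological operads and the Goodwillie derivatives of the identity}, Geom. Topol. 9 (2005).

\bibitem[Cor05]{Cor05} G. Corti\~nas, \emph{Cyclic homology of $H$-unital (pro-) algebras, Lie algebra homology of matrices, and a paper of Hanlon's}, arXiv:math/0504148.

\bibitem[CS22]{CS22} M. Ching and P. Salvatore, \emph{Koszul duality for topological $E_n$-operads}, Proc. Lond. Math. Soc. 125 (2022).

\bibitem[Dot23]{Dot23} V. Dotsenko, \emph{Stable homology of Lie algebras of derivations and homotopy invariants of wheeled operads}, arXiv:2311.18594.

\bibitem[FG12]{FG12} J. Francis and D. Gaitsgory, \emph{Chiral Koszul duality}, Selecta Math. 18 (2012).

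\bibitem[Han88]{Han88} P. Hanlon, \emph{On the complete $\mathrm{GL}(n,\mathbb C)$-decomposition of the stable cohomology of $\mathrm{gl}_n(A)$}, Trans. Amer. Math. Soc. 308 (1988).

\bibitem[Hen]{Hen} B. Hennion, \emph{The tangent complex of $K$-theory}, arXiv:1904.08268.

\bibitem[HTT]{HTT} J. Lurie, \emph{Higher Topos Theory}, Ann. of Math. Stud. 170, Princeton University Press, 2009.

\bibitem[Knu18]{Knu18} B. Knudsen, \emph{Higher enveloping algebras}, Geom. Topol. 22 (2018).

\bibitem[Lod92]{Lod92} J.-L. Loday, \emph{Cyclic Homology}, Grundlehren Math. Wiss. 301, Springer, 1992.

\bibitem[LQ84]{LQ84} J.-L. Loday and D. Quillen, \emph{Cyclic homology and the Lie algebra homology of matrices}, Comment. Math. Helv. 59 (1984).

\bibitem[NS18]{NS18} T. Nikolaus and P. Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018).

\bibitem[Pow25]{Pow25} G. Powell, \emph{Operads, modules over walled Brauer categories, and Koszul complexes}, arXiv:2512.20274.

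\bibitem[SS15]{SS15} S. Sam and A. Snowden, \emph{Stability patterns in representation theory}, Forum Math. Sigma 3 (2015).

\bibitem[SSW13]{SSW13} S. Sam, A. Snowden and J. Weyman, \emph{Homology of Littlewood complexes}, Selecta Math. 19 (2013).

\bibitem[Tsy83]{Tsy83} B. Tsygan, \emph{Homology of matrix Lie algebras over rings and the Hochschild homology}, Uspekhi Mat. Nauk 38 (1983).

\bibitem[Wod89]{Wod89} M. Wodzicki, \emph{Excision in cyclic homology and in rational algebraic $K$-theory}, Ann. of Math. 129 (1989).

\end{thebibliography}

\end{document}
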